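\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,a4}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem1}{Theorem 1}
\newtheorem*{theorem2}{Theorem 2}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CO}{{\mathcal O}}
\newcommand{\CP}{{\mathcal P}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\fs}{{\mathfrak s}}
\newcommand{\ft}{{\mathfrak t}}
\newcommand{\fu}{{\mathfrak u}}
\newcommand{\bi}{{\mathbf i}}
\newcommand{\DZ}{{\mathbb Z}}
\newcommand{\DC}{{\mathbb C}}
\newcommand{\hH}{{\widehat H}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\rad}{\operatorname{rad}}
\newcommand{\ol}{\overline}

\begin{document}

\title[Forms on paths and James's conjecture]{Bilinear forms on paths, binary digits, and James's conjecture}
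\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
James conjectured that a block of weight $w$ of a symmetric group in characteristic $p>w$ has the same decomposition matrix as the corresponding block of the complex Hecke algebra. Williamson found counterexamples whose weight is of order $(\log p)^2$. We show that for every large prime $p$ the conjecture fails already in weight $O(\log p)$. So any corrected bound on $p$ has to be at least exponential in the weight. The same holds for Hecke algebras in positive characteristic. The proof uses neither Soergel bimodules nor intersection cohomology. We compute a bilinear form on a space of paths directly, and we show that its reduction is governed by an integer whose binary digits can be prescribed.
\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a field of characteristic $p>0$, let $q\in F^\times$, and let $H_n(F,q)$ be the Iwahori--Hecke algebra of the symmetric group $\mathfrak S_n$. Denote by $e$ the smallest positive integer with $1+q+\dots+q^{e-1}=0$. For $q=1$ we have $e=p$, and $H_n(F,q)$ is the group algebra. A block of $H_n(F,q)$ is determined by an $e$-core and an integer $w\ge0$, its {\em weight}. The same data determine a block of $H_n(\DC,\zeta)$, where $\zeta$ is a primitive $e$-th root of unity, and the decomposition matrix of the latter block is known. This article is concerned with the following question: How large does $p$ have to be, in terms of $w$, for the two decomposition matrices to agree?

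James's conjecture \cite{J}, in its block form, says that $p>w$ suffices. This is true for $w\le4$ (see \cite{Fa} and the references there). It was disproved by Williamson \cite{W1}. He showed that the torsion primes in the intersection cohomology of Schubert varieties for $\mathrm{SL}_N$ grow at least exponentially with $N$, and that a torsion prime $p>\binom N2$ gives a counterexample for the symmetric group on $p\binom N2$ letters. Recent work on such torsion includes \cite{BT} and \cite{Hex}; in particular, every prime $p$ is known to occur in rank $O(\log p)$. A small counterexample for a Hecke algebra was computed by Speyer \cite{Sp}. Since the weight in Williamson's reduction is quadratic in the rank, one obtains counterexamples of weight $O((\log p)^2)$. In other words, a valid bound on $p$ has to be at least $\exp(c\sqrt w)$ for some $c>0$. To our knowledge this is the best result in the literature. Our main result removes the square root.

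\begin{theorem1}
There is an absolute constant $C$ with the following property. Suppose that $F$ has characteristic $p>0$ and that $e\ge C\log p$. Then for some $n\le Ce(\log p)^3$ the algebra $H_n(F,q)$ has a block of weight at most $C\log p$ whose decomposition matrix differs from that of the corresponding block of $H_n(\DC,\zeta)$.

In particular, for every sufficiently large prime $p$, James's conjecture fails for a $p$-block of weight at most $C\log p$ of a symmetric group on fewer than $p^2$ letters.
\end{theorem1}

So if $f$ is an increasing function such that the conjecture holds whenever $p>f(w)$, then $f(w)\ge\exp(cw)$ for large $w$ and an absolute constant $c>0$. To deduce this from Williamson's reduction one would need torsion primes of size $\exp(cN^2)$ for $\mathrm{SL}_N$.

We avoid that reduction and follow an idea of Fiebig \cite{Fi}. He puts a bilinear form on a space that has a basis of paths, in such a way that given operators have prescribed adjoints. The quotient by the radical then has a universal property that identifies it with a simple module. Over the $p$-adic integers, semisimplicity fails when such a form is faithful on a suitable piece but degenerate modulo $p$. In \cite{Fi} the steps of a path are simple roots and the operators generate a Lie algebra. In the present article the steps are moves of beads on an abacus and the operators generate an affine Hecke algebra. We construct weight spaces on which the form can be determined completely. This leads to the second main result. The standard modules that appear in it are defined in Section \ref{sec-paths}.

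\begin{theorem2}
There is an absolute constant $C'$ with the following property. Let $k\ge1$, and let $\kappa$ be an integer with $4(2^k-1)\le\kappa\le5(2^k-1)$. Then there are a standard module for the affine Hecke algebra on $d\le C'k$ letters and a weight $\bi$ such that, for any field $F$ and any $q\in F^\times$ with $e\ge C'k$, the following are equivalent.
\begin{enumerate}
\item The weight $\bi$ occurs in the simple quotient of the standard module.
\item $\kappa\ne0$ in $F$.
\end{enumerate}
\end{theorem2}

Here $F$ may have characteristic $0$, and $e=\infty$ is allowed. Theorem 1 follows because these simple modules occur in the restrictions of simple modules of $H_n(F,q)$ that lie in blocks of weight at most $d$.

\begin{remark}
Several ingredients are borrowed. The idea to realize a number from Schubert calculus as an Euler number that controls a form of rank one is Williamson's \cite{W1,W2}. So are the use of divided differences together with $x_1$ and $x_n$, and the device of moving an auxiliary strand out of the way after it has been used. In his construction all auxiliary strands cross each other, and in our setting each such crossing would add to the weight. The new point is to distribute the computation over a chain of cells of bounded size, and to pass the intermediate result from one cell to the next through the diagonal of a Grassmannian. The formulas in Section \ref{sec-paths} are those of Young's seminormal form, for the standard modules of Zelevinsky and Rogawski \cite{Z,R}. The method of deforming a lattice and studying it at primes of height one goes back to \cite{AJS}.
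\end{remark}

\begin{remark}
We prove no upper bound, so we do not claim that $\log p$ is the true order of the smallest weight of a counterexample. The constants are not optimized. The gain is in the weight only, as our bound for $n$ exceeds Williamson's by a factor $\log p$.
\end{remark}

\section{Motivation: sums over choices}\label{sec-mot}

The values of our form will be sums of rational functions, with one summand for each way of making a sequence of choices. We first look at a single choice.

\begin{lemma}\label{lemma-onestep}
Let $A$ be a commutative ring and $P\in A[z]$ a monic polynomial of degree $k\ge1$. For $g\in A[z]/(P)$ denote by $\int g$ the coefficient of $z^{k-1}$ in the representative of degree $<k$.
\begin{enumerate}
\item The pairing $(g,g')\mapsto\int gg'$ on $A[z]/(P)$ is perfect.
\item If $A$ is a domain and $P=\prod_a(z-u_a)$ with distinct $u_a\in A$, then
$$
\int g=\sum_a\frac{g(u_a)}{\prod_{a'\ne a}(u_a-u_{a'})}.
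$$
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\int z^{i+j}=0$ for $i+j<k-1$ and $\int z^{k-1}=1$. Hence (1). Statement (2) is Lagrange's interpolation formula.
\end{proof}

As an example take four pairs of indeterminates. From the $j$-th pair choose one element $z_j$, and call the other one $z_j'$. By the lemma, the sum
$$
\sum\frac{(z_2-z_1)(z_3-z_1)(z_4-z_2)(z_4-z_3)}{(z_1-z_1')(z_2-z_2')(z_3-z_3')(z_4-z_4')}
$$
over the sixteen choices is the coefficient of $z_1z_2z_3z_4$ in the numerator, which is $2$. No summand vanishes in characteristic $2$, but the sum does. We will arrange for a cancellation of this kind in a given characteristic $p$, using only $O(\log p)$ indeterminates.

\section{Operators on a space of paths}\label{sec-paths}

Let $F$ be any field and $q\in F^\times$. Define $e$ as in the introduction, with $e=\infty$ if no such integer exists. Set $\sigma(z)=qz+1$ and $[j]=\sigma^j(0)$ for $j\in\DZ$. Then $\sigma^j(z)=q^jz+[j]$, and $[j]=[j']$ if and only if $j\equiv j'$ modulo $e$.

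\subsection{Paths}
We consider {\em beads} $1,\dots,N$ that sit on {\em runners} labelled by integers. Bead $c$ starts on runner $c$ and has to reach a given runner $b_c$, where $c<b_c<e$. Set $d=\sum_c(b_c-c)$.

\begin{definition}
A {\em path} is a sequence $\pi=(c_1,\dots,c_d)$ in which each bead $c$ occurs $b_c-c$ times. Its $r$-th step moves the bead $c_r$ from its current runner $i_r$ to the runner $i_r+1$. The {\em weight} of $\pi$ is $\bi(\pi)=(i_1,\dots,i_d)$. An {\em inversion} of $\pi$ is a pair $r<s$ with $c_r<c_s$, and $\ell(\pi)$ is the number of inversions.
\end{definition}

Several beads may share a runner. The path without inversions is denoted by $\pi_0$. It moves bead $N$ all the way, then bead $N-1$, and so on. We call the steps of bead $c$ in $\pi_0$ the {\em round $c$}, and we write $\bi_0=\bi(\pi_0)$.

\begin{lemma}\label{lemma-pi0}
The only path of weight $\bi_0$ is $\pi_0$. A sequence obtained from $\bi_0$ by interchanging two consecutive entries in the same round is not the weight of a path.
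\end{lemma}

\begin{proof}
Consider a path whose weight is one of these sequences, and suppose that it agrees with $\pi_0$ before round $c$. Then the beads $>c$ have no steps left, and the beads $<c$ sit on runners $<c$. All entries in round $c$ are $\ge c$. So all these steps are made by bead $c$, and the entries are increasing. Both statements follow by descending induction on $c$.
\end{proof}

\subsection{The standard module}
Let $\hH$ be the $F$-algebra generated by $H_d(F,q)$, with its generators $T_r$ satisfying $(T_r-q)(T_r+1)=0$, and by commuting elements $J_1,\dots,J_d$. The relations are $T_rJ_s=J_sT_r$ for $s\ne r,r+1$, and
\begin{equation}\label{eq-rel}
J_{r+1}T_r-T_rJ_r=1+(q-1)J_{r+1}=T_rJ_{r+1}-J_rT_r.
\end{equation}
For $q=1$ this is the degenerate affine Hecke algebra. For $q\ne1$ it is the polynomial part of the affine Hecke algebra, with the usual generators $1+(q-1)J_r$. In both cases the products of an element $T_x$, $x\in\mathfrak S_d$, with a monomial in the $J_r$ form a basis. There is an antiautomorphism $\ast$ that fixes the generators. A bilinear form on a module is {\em contravariant} if $x^\ast$ is adjoint to $x$ for all $x\in\hH$.

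Let $u$ be a simultaneous eigenvector of the $J_s$, and suppose that the eigenvalues $y$ of $J_r$ and $y'$ of $J_{r+1}$ are distinct. Then \eqref{eq-rel} implies:
\begin{itemize}
\item[$(\ast)$] For $\beta=(1+(q-1)y')/(y'-y)$, the vector $(T_r-\beta)u$ is zero or a simultaneous eigenvector, with $y$ and $y'$ interchanged. If $y=\sigma(y')$, then $\beta=-1$.
\end{itemize}

Let $\CO$ be the localization of $F[t_1,\dots,t_N]$ at the origin, $\fm$ its maximal ideal and $K$ its quotient field. Fix an integer $h$. For a path $\pi$ set
$$
y_r(\pi)=\sigma^{h-i_r}(t_{c_r})\in\CO .
$$
Let $M$ be the $\hH\otimes_F\CO$-module that is generated by a vector $v$ with the relations
\begin{equation}\label{eq-v}
J_rv=y_r(\pi_0)v,\qquad T_rv=-v\ \text{ if $r$ and $r+1$ lie in the same round.}
\end{equation}
It is induced from a character of a parabolic subalgebra. So it has an $\CO$-basis $\{m_\pi\}$ indexed by all paths, with $m_{\pi_0}=v$ and $m_{s_r\pi}=T_rm_\pi$ if $c_r>c_{r+1}$. Here $s_r$ interchanges $c_r$ and $c_{r+1}$. Moreover, $J_rm_\pi-y_r(\pi)m_\pi$ is a combination of vectors $m_\rho$ with $\ell(\rho)<\ell(\pi)$. We call $\ol M=M/\fm M$ the {\em standard module}.

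The sequence $(y_r(\pi))_r$ determines $\pi$. Hence $M\otimes K$ has a basis of simultaneous eigenvectors $f_\pi$, where $f_\pi-m_\pi$ is a combination of vectors $m_\rho$ with $\ell(\rho)<\ell(\pi)$. By $(\ast)$ we have $T_rf_\pi=-f_\pi$ if $c_r=c_{r+1}$, and $T_rf_\pi\in Kf_\pi+Kf_{s_r\pi}$ in any case.

Modulo $\fm$, the sequence $(y_r(\pi))_r$ is $([h-i_r])_r$, and this determines the weight of $\pi$. Hence $M=\bigoplus_\bi M_\bi$, where $M_\bi$ is the intersection of $M$ with the span of the $f_\pi$ of weight $\bi$, and the projections are polynomials in the $J_r$ over $\CO$. The projections $\tilde m_\pi$ of the $m_\pi$ of weight $\bi$ form a basis of $M_\bi$, which is unitriangular with respect to the $f_\pi$. For a finite dimensional $\hH$-module $U$ we denote by $U_\bi$ the simultaneous generalized eigenspace for the eigenvalues $[h-i_r]$.

\subsection{A bilinear form on $M$}
By Lemma \ref{lemma-pi0} we have $M_{\bi_0}=\CO v$. Let $\varphi\colon M\to\CO$ be the coefficient of $v$ in the projection onto $M_{\bi_0}$. Over $K$ it is the coefficient of $f_{\pi_0}$. The description of $T_rf_\pi$ above shows that $\varphi(T_rm)=-\varphi(m)$ if $r$ and $r+1$ lie in the same round. Also $\varphi(J_rm)=y_r(\pi_0)\varphi(m)$. Hence
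$$
(xv,m):=\varphi(x^\ast m)
$$
is a well-defined contravariant form on $M$ with values in $\CO$. The $f_\pi$ are mutually orthogonal, so the form is symmetric. Set $\gamma_\pi=(f_\pi,f_\pi)$.

\begin{lemma}\label{lemma-norm}
Up to a unit in $\CO$ we have $\gamma_\pi=\prod_{c<c'}(t_c-t_{c'})^{n_{cc'}(\pi)}$. Here $n_{cc'}(\pi)$ is the number of steps in which $c'$ leaves a runner occupied by $c$, minus the number of steps in which $c'$ arrives on a runner occupied by $c$.
\end{lemma}

\begin{proof}
Suppose that $c_r>c_{r+1}$, and write $y=y_r(\pi)$ and $y'=y_{r+1}(\pi)$. Triangularity and $(\ast)$ give $f_{s_r\pi}=(T_r-\beta)f_\pi$. Hence
$$
\frac{\gamma_{s_r\pi}}{\gamma_\pi}=(q-1)\beta+q-\beta^2=\frac{(y'-\sigma(y))(\sigma(y')-y)}{(y'-y)^2}.
$$
As $\gamma_{\pi_0}=1$, the element $\gamma_\pi$ is the product of these factors over all inversions of $\pi$. Consider an inversion that consists of a step of $c$ from runner $j$ and a later step of $c'>c$ from runner $j'$. Its factor is a unit times $(t_c-t_{c'})^a$, where $a=1$ if $|j-j'|=1$, $a=-2$ if $j=j'$, and $a=0$ otherwise.

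Now fix the step of $c'$, and suppose that $c$ sits on runner $u$ at that time. Then $j$ runs through $c,\dots,u-1$, and $c\le j'-1$. So the exponents add up to $1$ if $u=j'$, to $-1$ if $u=j'+1$, and to $0$ otherwise.
\end{proof}

\subsection{The simple quotient and its universal property}
Set $V=\ol M/\rad(\cdot,\cdot)$. The following is the analogue of the universal property of the path modules in \cite{Fi}.

\begin{lemma}\label{lemma-univ}
The $\hH$-module $V$ is simple. Let $U$ be a finite dimensional $\hH$-module with a non-degenerate contravariant form, and suppose that $U$ is generated by vectors that satisfy \eqref{eq-v} modulo $\fm$. Then $U$ is a direct sum of copies of $V$.
\end{lemma}

\begin{proof}
A submodule of $\ol M$ that is not contained in the radical contains an element on which $\varphi$ does not vanish. Hence it contains $v$. As $(v,v)=1$, the module $V$ is simple.

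Each of the given generators of $U$ defines a homomorphism $\ol M\to U$. The image of the radical is a submodule in which the weight $\bi_0$ does not occur. Distinct generalized eigenspaces are orthogonal, so this submodule is orthogonal to all generators, and hence to $U$. So it is zero, and $U$ is a sum of quotients of $V$.
\end{proof}

\section{The connection to symmetric groups and Hecke algebras}\label{sec-sym}

In this section $e$ is finite. We write $H_n=H_n(F,q)$.

\subsection{Specht modules}
We use the following facts from \cite[Chapters 3 and 5]{M}, written for left modules. The Jucys--Murphy elements $J_1,\dots,J_n\in H_n$ satisfy the relations of Section \ref{sec-paths}. For a partition $\lambda$ of $n$, the Specht module $S^\lambda$ has a basis $\{m_\ft\}$ indexed by the standard tableaux, and it carries a contravariant form. Let $D^\lambda$ be the quotient by the radical. The residue of a box is its content modulo $e$, and $\trianglerighteq$ is the dominance order.
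\begin{enumerate}
\item[(a)] If $\ft$ and $s_r\ft$ are standard and $r$ lies in a higher row of $\ft$ than $r+1$, then $m_{s_r\ft}=T_rm_\ft$.
\item[(b)] If $a$ is the content of the box of $r$ in $\ft$, then $J_rm_\ft-[a]m_\ft$ is a combination of vectors $m_\fs$ with $\fs\vartriangleright\ft$.
\item[(c)] The non-zero $D^\nu$ are the simple modules. They are indexed by the $e$-restricted partitions, and $[S^\nu:D^\nu]=1$ for these. If $[S^\lambda:D^\nu]\ne0$, then $\lambda\trianglerighteq\nu$.
\item[(d)] Two partitions lie in the same block if and only if they have the same multiset of residues. An $e$-core is alone in its block, and this block is a matrix algebra over $F$.
\end{enumerate}

\subsection{The partitions $\mu$ and $\lambda$}
Consider the set
$$
B=\{e(N-c)+j\mid 1\le c\le N,\ 0\le j\le c\}.
$$
We say that $e(N-c)+j$, for $0\le j<e$, lies on {\em level} $c$ and on runner $j$. Let $\mu$ be the partition whose conjugate has the set of $\beta$-numbers $B$. It is an $e$-core, since $z\in B$ and $z\ge e$ imply $z-e\in B$. We identify the bead $c$ with the largest element $e(N-c)+c$ on level $c$. Let $\lambda$ be obtained from $\mu$ by replacing this element with $e(N-c)+b_c$, for each $c$. Set $m=|\mu|$ and $n=|\lambda|=m+d$.

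From now on we take $h=|B|-1$. Then moving a $\beta$-number from runner $j$ to runner $j+1$ adds a box of residue $h-j$. The bead $c$ adds its boxes to a single column $k_c$, and $k_1<\dots<k_N$. The boxes of bead $c+1$ lie strictly above those of bead $c$. So the standard tableaux of shape $\lambda/\mu$ are the same as paths, and $\pi_0$ is the tableau that is filled from top to bottom.

\begin{lemma}\label{lemma-weight}
The block of $\lambda$ has weight at most $d$, and $n\le2eN^3$.
\end{lemma}

\begin{proof}
The weight is the number of pairs that consist of a $\beta$-number and a smaller unoccupied position on the same runner. On level $c'$ the runners $0,\dots,c'-1$ are occupied. So a $\beta$-number that has not been moved contributes nothing, and the bead $c$ contributes at most the number of $c'$ with $c<c'\le b_c$. This gives the first claim. The second holds because there are at most $2N^2$ $\beta$-numbers, all smaller than $eN$.
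\end{proof}

\subsection{Restriction of $D^\lambda$}
For an $H_n$-module $X$ denote by $X[\mu]$ the component of its restriction to $H_m$ that lies in the block of $\mu$. By (b) and (d), this is the sum of those generalized eigenspaces of $J_1,\dots,J_m$ whose multiset of residues is that of $\mu$. The elements $T_{m+r}$ and $J_{m+r}$, $r\ge1$, commute with $H_m$ and turn $X[\mu]$ into an $\hH$-module.

\begin{proposition}\label{prop-res}
$D^\lambda[\mu]$ is a non-zero direct sum of copies of $V$.
\end{proposition}

\begin{proof}
Let $E$ be the projection from $S^\lambda$ onto $U=S^\lambda[\mu]$. By (d), the first $m$ entries of a standard tableau have the residues of $\mu$ only if they fill $\mu$. Such a tableau is a pair $(\fu,\pi)$ of a standard $\mu$-tableau and a path. By (b), the vectors $Em_{(\fu,\pi)}$ form a basis of $U$. By (a), the $\hH$-module $U$ is generated by the vectors $Em_{(\fu,\pi_0)}$. These lie in $U_{\bi_0}$ by (b), because $(\fu',\pi)\trianglerighteq(\fu,\pi_0)$ implies $\pi=\pi_0$.

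By (d) we have $U\cong S^\mu\otimes P$ for an $\hH$-module $P$, and $\dim P_\bi$ is the number of paths of weight $\bi$. Lemma \ref{lemma-pi0} and $(\ast)$ show that $P_{\bi_0}$ is a line whose vectors satisfy \eqref{eq-v} modulo $\fm$. So $U$ is generated by such vectors, and so is its quotient $D^\lambda[\mu]$. The form on $D^\lambda$ is non-degenerate on $D^\lambda[\mu]$. By Lemma \ref{lemma-univ}, $D^\lambda[\mu]$ is a direct sum of copies of $V$.

It remains to see that it is not zero. Some composition factor $D^\nu$ of $S^\lambda$ has $D^\nu[\mu]_{\bi_0}\ne0$, and then $S^\nu[\mu]_{\bi_0}\ne0$. So $\nu$ is obtained from $\mu$ by successively moving $\beta$-numbers from the runners listed in $\bi_0$. None of these moves changes a level. In the rounds $N,\dots,c$ only runners $\ge c$ occur, so the $\beta$-numbers on the levels $<c$ are not moved. Hence these rounds add boxes only to columns $\ge k_c$.

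By (c) we have $\lambda\trianglerighteq\nu$. So $\nu/\mu$ has at most as many boxes in the columns $>k_c$ as $\lambda/\mu$. The rounds $N,\dots,c+1$ already supply this number of boxes. Hence round $c$ adds all its boxes to column $k_c$. As this holds for every $c$, we have $\nu=\lambda$.
\end{proof}

\section{The form on a weight space}\label{sec-plans}

We now describe weights $\bi$ for which we can decide whether $V_\bi$ is zero.

\subsection{Plans and galleries}
Divide the beads $1,\dots,N$ into intervals, called {\em classes}. Their natural order is the {\em initial order}. An {\em arrangement} is a finite sequence of {\em strands}. Each strand has a class and a positive integer {\em thickness}, and the thicknesses of the strands of a class add up to its cardinality.

A {\em move} merges a group of consecutive strands into one strand and then splits it again. We allow the following moves.
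\begin{itemize}
\item In an {\em inner move}, all strands of the group have the same class. The merged strand is split into one or more strands of that class.
\item In a {\em contact}, the group consists of two strands of different classes, and the class of the left one comes first in the initial order. The merged strand is split into the same two strands. The contact is a {\em touch} if their order is kept, and a {\em crossing} if it is reversed.
\end{itemize}
A {\em stage} consists of moves performed simultaneously on disjoint groups.

\begin{definition}
A {\em plan} is a finite sequence of stages. It starts with $N$ strands of thickness one in the initial order, and it ends with one strand for each class. This defines the {\em final order} of the classes. We require that every contact leaves its two strands in the final order.

A {\em gallery} assigns a set of beads to each strand at each time. At the start the $c$-th strand carries the bead $c$. A merged strand carries the union, and a split distributes the beads in any way that respects the thicknesses. At the end each strand has to carry its class.
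\end{definition}

A gallery is {\em pure} if, between the stages, each strand carries only beads of its own class. A {\em cut} is a set $I$ of beads that is the union of an initial segment of classes in the final order. A contact {\em straddles} $I$ if exactly one of its two classes is contained in $I$. We call a plan {\em rigid} if each contact straddles a cut that is not straddled by any touch of a later stage.

\begin{lemma}\label{lemma-rigid}
Every gallery of a rigid plan is pure.
\end{lemma}

\begin{proof}
Fix a gallery and a cut $I$. For an initial segment $X$ of an arrangement let $a(X)$ be the number of beads from $I$ that it carries. Let $a_0(X)$ be the total thickness of its strands whose classes lie in $I$. We claim that $a(X)\ge a_0(X)$ at any time after which no touch straddles $I$.

At the end we have equality. We go back one stage at a time. If $X$ does not end inside the group of a move, then both numbers are unchanged by the stage. Otherwise let $X^-\subset X\subset X^+$ be the initial segments that end just before and just after this group. The claim holds for these. The move is not a straddling touch, and before a straddling crossing the left strand has its class outside $I$. So one of the following holds.
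\begin{itemize}
\item All strands in $X\setminus X^-$ have their class outside $I$. Then $a(X)\ge a(X^-)\ge a_0(X^-)=a_0(X)$.
\item All strands in $X^+\setminus X$ have their class in $I$. If $s$ is their total thickness, then $a(X)\ge a(X^+)-s\ge a_0(X^+)-s=a_0(X)$.
\end{itemize}
This proves the claim.

Now suppose that the gallery is pure before some stage. Inner moves preserve purity. For a contact choose $I$ as in the definition of rigidity. After the stage let $X^-$ be the segment before its two strands, and let $X$ consist of $X^-$ and the left strand. The class of this strand lies in $I$. We have $a(X^-)=a_0(X^-)$ and $a(X)\ge a_0(X)$. So the left strand carries only beads from $I$, and these are the beads of its own class.
\end{proof}

So a gallery of a rigid plan amounts to an arbitrary choice of the distributions in the inner moves. For a gallery $g$ set
$$
\varepsilon(g)=\prod_{\text{touches}}\ \prod_{c,c'}(t_{c'}-t_c),\qquad
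\Delta_0(g)=\prod_{\text{inner moves}}\ \prod_{c,c'}(t_c-t_{c'}).
$$
In both cases $(c,c')$ runs through the pairs of beads in the group such that, after the move, the strand of $c$ is to the left of the strand of $c'$. The degrees of these polynomials do not depend on $g$. We call the plan {\em balanced} if they are equal, and we then set
$$
\kappa=\sum_g\varepsilon(g)/\Delta_0(g).
$$
We will see below that $\kappa$ is an integer.

\subsection{The weight associated with a plan}\label{subsec-weight}
Fix a rigid and balanced plan with $R\ge1$ stages in which no strand, merged or not, is thicker than $a$. If we also count the moments between merging and splitting, we obtain sequences of strands numbered $\rho=0,\dots,2R$. Of two consecutive ones, one is finer than the other. In the $\rho$-th sequence we place a strand on the runner $u+\rho a$, where $u$ is the total thickness of this strand and all strands to its left. Let $b_c$ be the runner of the final strand of the class of $c$. We assume that $e>N+2Ra$.

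To pass from $\rho$ to $\rho+1$ we go through the strands of the finer sequence from right to left. If such a strand has thickness $s$, and has to get from runner $j$ to runner $j'$, then $j<j'$, and we write down
$$
\underbrace{j,\dots,j}_{s},\ \underbrace{j+1,\dots,j+1}_{s},\ \dots,\ \underbrace{j'-1,\dots,j'-1}_{s}.
$$
We call each of these runs of $s$ entries a {\em bundle}. Let $\bi$ be the concatenation of all bundles, and let $\CP$ be the set of paths of weight $\bi$.

When a strand is moved, the runners strictly between $j$ and $j'$ are empty. So an element of $\CP$ is the same as a gallery together with an ordering of the beads in each bundle. Lemma \ref{lemma-rigid} now has two consequences.

First, the class of the bead $c_r$ does not depend on $\pi\in\CP$. Let $X_r$ be the set of beads of this class that sit on runner $i_r$ before the $r$-th step. Then $|X_r|$ does not depend on $\pi$, and $\CP$ is obtained by choosing $c_r\in X_r$ arbitrarily, for $r=1,\dots,d$.

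Second, beads $c<c'$ of different classes share a runner only in a contact. There it is $c$ that arrives on the runner of $c'$. The bead $c'$ is the first to leave if and only if the contact is a touch. We write $\varepsilon(\pi)$ for the value of $\varepsilon$ on the gallery of $\pi$. Then Lemma \ref{lemma-norm} shows:
\begin{itemize}
\item[$(\ast\ast)$] If $c$ and $c'$ lie in different classes, then $t_c-t_{c'}$ has the same exponent in $\gamma_\pi$ and in $\varepsilon(\pi)$.
\end{itemize}

\subsection{An algebra of functions on paths}
Let $A$ be the $\CO$-algebra of functions $\CP\to\CO$ that is generated by the functions $z_r(\pi)=t_{c_r}$. It acts on $M_\bi$ by self-adjoint operators, with $z_r$ acting as $\sigma^{i_r-h}(J_r)$. A function $g$ multiplies $f_\pi$ by $g(\pi)$. Each strand in a touch is moved by a bundle, so $\varepsilon\in A$. Set
$$
\Delta(\pi)=\prod_{r}\ \prod_{c\in X_r\setminus\{c_r\}}(t_{c_r}-t_c),\qquad
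\int g=\sum_{\pi\in\CP}\frac{g(\pi)}{\Delta(\pi)}.
$$

\begin{lemma}\label{lemma-int}
\begin{enumerate}
\item $A$ is free over $\CO$, and $(g,g')\mapsto\int gg'$ is a perfect pairing with values in $\CO$.
\item $\kappa$ is an integer, and the set of all $\int g\varepsilon$ modulo $\fm$, for $g\in A$, is $F\kappa$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $A_r$ be the algebra generated by $z_1,\dots,z_r$, viewed as functions of the first $r$ steps. The polynomial $P_r(z)=\prod_{c\in X_r}(z-t_c)$ has coefficients in $A_{r-1}$. Indeed, it arises from a monic polynomial over $\CO$ by multiplying with, and dividing by, factors $z-z_s$ with $s<r$. At each point its roots are distinct, and they are the possible values of $z_r$. Hence $A_r\cong A_{r-1}[z]/(P_r)$. By Lemma \ref{lemma-onestep}, $\int$ is the composition of the functionals $A_r\to A_{r-1}$ considered there. This proves (1). The same argument works with $\DZ[t_1,\dots,t_N]$ in place of $\CO$.

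(2) Up to a fixed sign, $\Delta(\pi)$ is the product of $\Delta_0$ and of the Vandermonde determinants $\prod_{r<s}(z_r-z_s)$ of all bundles. Let $g$ be a monomial in the $z_r$. We first sum over the orderings within the bundles. This gives
$$
\int g\varepsilon=\pm\sum_{\text{galleries}}g^\natural\,\varepsilon/\Delta_0,
$$
where the integer polynomial $g^\natural$ is obtained by antisymmetrizing $g$ in each bundle and dividing by the Vandermonde determinants. As the plan is balanced, $\int g\varepsilon$ is a homogeneous polynomial in the $t_c$ of the same degree as $g^\natural$. So either it lies in $\fm$, or $g^\natural$ is a constant and $\int g\varepsilon=\pm g^\natural\kappa$. For a product $g$ of staircase monomials, one for each bundle, we have $g^\natural=1$. Both claims follow.
\end{proof}

\subsection{The criterion}

\begin{theorem}\label{thm-criterion}
For a rigid and balanced plan, and $\bi$ as in Section \ref{subsec-weight}, the following are equivalent.
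\begin{enumerate}
\item $V_\bi\ne0$.
\item $\kappa\ne0$ in $F$.
\end{enumerate}
\end{theorem}

\begin{proof}
The weight spaces are orthogonal. So (1) holds if and only if the form on $M_\bi$ is non-zero modulo $\fm$. Let $m,m'\in M_\bi$, and let $\eta(\pi)$ be the value of the form on their components in $Kf_\pi$. Then $(gm,m')=\sum_\pi g(\pi)\eta(\pi)$ for $g\in A$. We claim that
\begin{equation}\label{eq-div}
\sum_{\pi\in\CP}g(\pi)\eta(\pi)/\varepsilon(\pi)\in\CO\qquad\text{for all $g\in A$.}
\end{equation}
As $\CO$ is factorial, it suffices to check this after localizing at a prime $\fp$ of height one.

Suppose that $\fp$ is generated by $t_c-t_{c'}$, where $c$ and $c'$ lie in different classes. At the first step in which two paths in $\CP$ differ, they move two beads of the same class. So the values of some $z_r$ on them differ by a unit of $\CO_\fp$. Hence $A_\fp$ contains all functions $\CP\to\CO_\fp$. It follows that $(M_\bi)_\fp$ contains the $f_\pi$, as they are components of the $\tilde m_\pi$. By unitriangularity they form a basis. So $\eta(\pi)\in\gamma_\pi\CO_\fp$, and by $(\ast\ast)$ each summand in \eqref{eq-div} lies in $\CO_\fp$.

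For any other $\fp$, all values of $\varepsilon$ are units in $\CO_\fp$. From $\prod_\pi(\varepsilon-\varepsilon(\pi))=0$ we see that $\varepsilon$ is a unit in $A_\fp$. So the sum in \eqref{eq-div} equals $(g\varepsilon^{-1}m,m')\in\CO_\fp$. This proves the claim.

By \eqref{eq-div} and Lemma \ref{lemma-int} (1) there is an element $\theta\in A$ with $\eta=\theta\varepsilon/\Delta$. Hence
\begin{equation}\label{eq-form}
(gm,m')=\int g\theta\varepsilon\qquad\text{for all $g\in A$.}
\end{equation}
If $\kappa=0$ in $F$, then Lemma \ref{lemma-int} (2) gives $(m,m')\in\fm$. So (1) implies (2).

For the converse let $\pi\in\CP$ be the path that always moves the smallest bead in $X_r$. Let $c<c'$ be beads of the same class. They start with $c$ on the left, and they end on the same runner. Whenever they share a runner, $c$ leaves first, and their next meeting begins with the arrival of $c'$. So the exponent of $t_c-t_{c'}$ in $\gamma_\pi$ is the negative of its exponent in $\Delta(\pi)$. Together with $(\ast\ast)$ this shows that $\gamma_\pi\Delta(\pi)/\varepsilon(\pi)$ is a unit in $\CO$. For $m=m'=\tilde m_\pi$ this element is $\theta(\pi)$. All values of a function in $A$ are congruent modulo $\fm$. So all values of $\theta$ are units, and $\theta$ is a unit in $A$. By \eqref{eq-form} we have $(g\theta^{-1}m,m)=\int g\varepsilon$. If $\kappa\ne0$ in $F$, this is a unit for a suitable $g$.
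\end{proof}

\section{Plans with prescribed binary digits}\label{sec-digits}

\subsection{The number $\kappa$ as an integral}
Fix a rigid plan and a class of cardinality $s$. At each moment, including those between merging and splitting in an inner move, the thicknesses of its strands define a type of partial flags in $\DC^s$. Consider the variety of all sequences of flags of these types in which, of any two consecutive flags, one refines the other. We start this sequence at a moment when the class is a single strand; in the plans below, each class is merged in the first stage. This variety is a tower of Grassmann bundles. Let $Z$ be the product of these varieties over all classes.

The fixed points of the diagonal torus in $Z$ are the galleries. We normalize the weights such that the $t_c$ of the beads on a strand are the Chern roots of the dual of the corresponding subquotient. Then $\Delta_0$ is the Euler class of the tangent space. The function $\varepsilon$ is the restriction of the product, over all touches, of the Euler classes of $\Hom(S,Q)$. Here $Q$ is the subquotient of the left strand and $S$ is that of the right strand. Denote this product, in ordinary cohomology, by $\varepsilon$ as well. If $\int_Z\varepsilon\ne0$, then the plan is balanced, and the localization formula \cite{AB} gives
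$$
\kappa=\int_Z\varepsilon.
$$
Along each tower the integral is computed step by step. Splitting a strand is a pull-back between partial flag varieties, and merging strands is a push-forward. Crossings have no effect.

We only use classes of cardinality $1$ and $5$, and the following touches.
\begin{itemize}
\item In a {\em left dot}, a class of cardinality $1$ touches the first strand of a class of cardinality $5$. This multiplies by the top Chern class of the dual of the first subspace.
\item In a {\em right dot}, the last strand of a class of cardinality $5$ touches a class of cardinality $1$. This multiplies by the top Chern class of the last quotient.
\item In a {\em link}, two classes of cardinality $5$, both split into strands of thickness $(3,2)$, touch each other. This multiplies by the class of the diagonal in $\Gr\times\Gr$, where $\Gr$ is the Grassmannian of $3$-planes in $\DC^5$.
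\end{itemize}
For the last statement, note that the identity of $\DC^5$ induces a section of $\Hom(S,Q)$ whose zero scheme is the diagonal.

\subsection{Four programs}
A {\em program} is a sequence of inner moves and dots for a class of cardinality $5$ that starts and ends with thicknesses $(3,2)$. It defines an operator on $H^\ast(\Gr)$.

The cohomology ring of the variety of full flags in $\DC^5$ is the quotient of $\DZ[x_1,\dots,x_5]$ by the symmetric polynomials without constant term. On it, a left dot acts by $x_1$ and a right dot acts by $-x_5$. Merging and resplitting the strands $j$ and $j+1$ acts by the divided difference $\partial_j=(x_j-x_{j+1})^{-1}(1-s_j)$. Set $\omega_j=x_1+\dots+x_j$, so $\omega_0=\omega_5=0$. For $1\le l\le3$ define the operators
$$
C_l=\partial_l\cdots\partial_1x_1^l,\qquad B_l=\partial_{5-l}\cdots\partial_4(-x_5)^l.
$$

\begin{lemma}\label{lemma-CB}
For $1\le j\le4$ we have
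$$
C_l\omega_j=\begin{cases}\omega_{j-1}+\omega_{l+1},&j\le l,\\ \omega_j,&j>l,\end{cases}\qquad
B_l\omega_j=\begin{cases}\omega_{j+1}+\omega_{4-l},&j\ge5-l,\\ \omega_j,&j<5-l.\end{cases}
$$
\end{lemma}

\begin{proof}
The complete symmetric polynomials satisfy $\partial_jh_a(x_1,\dots,x_j)=h_{a-1}(x_1,\dots,x_{j+1})$, and $\omega_j$ commutes with $\partial_i$ for $i\ne j$. This settles $C_l\omega_j$ for $j>l$. For $j\le l$ put $a=l-j+1$. Then $\partial_{j-1}\cdots\partial_1(x_1^l\omega_j)=\omega_jh_a(x_1,\dots,x_j)$. By the Leibniz rule, $\partial_j$ maps this to
$$
\omega_{j-1}h_{a-1}(x_1,\dots,x_{j+1})+h_a(x_1,\dots,x_{j+1}).
$$
The remaining $a-1$ divided differences give $\omega_{j-1}+\omega_{l+1}$. The formula for $B_l$ follows by applying the automorphism $x_j\mapsto-x_{6-j}$. It interchanges $\omega_j$ with $\omega_{5-j}$, and $\partial_j$ with $\partial_{5-j}$.
\end{proof}

In $H^\ast(\Gr)$ consider the classes
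$$
s_{11}=x_1x_2+x_1x_3+x_2x_3,\qquad s_2=h_2(x_1,x_2,x_3)=x_4x_5.
$$
(From here on $s_2$ denotes this class.) Pieri's rule gives $\int_{\Gr}s_2^3=1$ and $\int_{\Gr}s_{11}s_2^2=0$.

\begin{lemma}\label{lemma-programs}
There are programs $G_{\rm in}$, $G_0$, $G_1$ and $G_{\rm out}$, each with at most $13$ dots on either side, with the following properties.
\begin{enumerate}
\item $G_{\rm in}(1)=s_{11}$.
\item $G_\delta(s_{11})=2s_{11}+(4+\delta)s_2$ and $G_\delta(s_2)=s_2$ for $\delta\in\{0,1\}$.
\item $\int_{\Gr}G_{\rm out}(s_{11})=0$ and $\int_{\Gr}G_{\rm out}(s_2)=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $G_{\rm in}$ split the last strand, apply three right dots, and merge again. This gives $\partial_4(-x_5)^3=h_2(x_4,x_5)=s_{11}$. The program $G_{\rm out}$ consists of two right dots, so it multiplies by $s_2^2$.

For $G_\delta$ split into five strands and apply
$$
\partial_2\partial_1x_1^3\circ B_1B_3C_2C_2\circ(C_1C_3)^\delta\circ\partial_3.
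$$
We have $\partial_3s_{11}=\omega_2$ and $\partial_3s_2=\omega_4$. By Lemma \ref{lemma-CB}, $C_1C_3$ maps $\omega_2$ to $\omega_2+\omega_4$ and fixes $\omega_4$. The operators $C_2$, $C_2$, $B_3$, $B_1$ then act successively as follows:
\begin{gather*}
\omega_2\mapsto\omega_1+\omega_3\mapsto2\omega_3\mapsto2\omega_1+2\omega_4\mapsto2\omega_1+2\omega_3,\\
\omega_4\mapsto\omega_4\mapsto\omega_4\mapsto\omega_1\mapsto\omega_1.
\end{gather*}
Finally, $\partial_2\partial_1x_1^3$ maps $\omega_1$ to $s_2$, and $\omega_3$ to $\omega_3^2=s_2+s_{11}$. So we obtain the values in (2), as classes on the variety of full flags.

It remains to return to thicknesses $(3,2)$. Apply a left dot and merge the first two strands. Then apply a left dot, which now acts by $x_1x_2$, and merge with the next strand. Then apply a right dot and merge the last two strands. Each of the three dots is the class of a point on the fibres of the subsequent push-forward. So this procedure is left inverse to the pull-back from $\Gr$. In total we have used at most $13$ left dots and $5$ right dots.
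\end{proof}

\subsection{A chain of cells}
Let $k\ge1$ and $\delta_1,\dots,\delta_k\in\{0,1\}$. We take $N=36(k+2)$ beads and divide them into consecutive {\em cells} $j=0,\dots,k+1$. In the initial order, cell $j$ consists of
$$
\mathsf L_j,\quad\mathsf P_j,\quad\mathsf W_j,\quad\mathsf R_j.
$$
Here $\mathsf P_j$ and $\mathsf W_j$ are classes of cardinality $5$. Each of $\mathsf L_j$ and $\mathsf R_j$ is a {\em stock} of $13$ classes of cardinality $1$. We assign the programs $G_{\rm in},G_{\delta_1},\dots,G_{\delta_k},G_{\rm out}$ to $\mathsf W_0,\dots,\mathsf W_{k+1}$. The plan consists of the following phases. Each phase is carried out in all cells simultaneously.
\begin{enumerate}
\item Merge each of $\mathsf P_j$ and $\mathsf W_j$, and split it into thicknesses $(3,2)$.
\item Link $\mathsf P_j$ with $\mathsf W_j$.
\item Let the members of $\mathsf L_j$ cross both strands of $\mathsf P_j$.
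\item Run the program of $\mathsf W_j$. For a dot use the adjacent member of $\mathsf L_j$ or $\mathsf R_j$. After its touch, this member moves away from $\mathsf W_j$ by crossing all unused members of its stock.
\item For $j\le k$, let the members of $\mathsf R_j$ cross both strands of $\mathsf P_{j+1}$.
\item For $j\le k$, link $\mathsf W_j$ with $\mathsf P_{j+1}$.
\item Merge each of $\mathsf P_j$ and $\mathsf W_j$ into one strand.
\end{enumerate}
The final order is
$$
\mathsf P_0,\mathsf L_0,\mathsf W_0,\mathsf P_1,\mathsf R_0,\mathsf L_1,\mathsf W_1,\mathsf P_2,\mathsf R_1,\dots,\mathsf L_{k+1},\mathsf W_{k+1},\mathsf R_{k+1}.
$$
Within a stock, a member that was used earlier ends up further away from $\mathsf W_j$, and the unused members are nearest. Each contact starts in the initial order and ends in the final order, so this is a plan. No strand is thicker than $5$, and the number $R$ of stages is bounded by an absolute constant $R_0$.

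\begin{proposition}\label{prop-chain}
This plan is rigid and balanced, and
$$
\kappa=4(2^k-1)+\sum_{j=1}^k\delta_j2^{j-1}.
$$
\end{proposition}

\begin{proof}
For each contact we give a cut as in the definition of rigidity, by naming the place in the final order at which it ends.
\begin{itemize}
\item For the contacts in phases (2) and (3), cut just before $\mathsf L_j$.
\item For a left dot and the crossings that follow it, cut just after the member used.
\item For a right dot and the crossings that follow it, cut just before the member used.
\item For the contacts in phase (5), cut just after $\mathsf P_{j+1}$.
\item For the link in phase (6), cut just after $\mathsf W_j$.
\end{itemize}
In each case the contact straddles the cut. The touches after phase (2) are the dots and the links of phase (6). In the final order, those of cell $j$ involve only classes in the interval from $\mathsf L_j$ to $\mathsf R_j$, and these intervals are disjoint. So none of them straddles a cut of the first kind. A later dot in the same cell uses a member that is nearer to $\mathsf W_j$, or one that lies on the other side of $\mathsf W_j$. The link of phase (6) involves two classes that lie between $\mathsf L_j$ and $\mathsf R_j$. So no later touch straddles a cut of the second, third or fourth kind. There are no touches after phase (6). Hence the plan is rigid.

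The factor of $Z$ that belongs to $\mathsf P_j$ is $\Gr$. Integrating over it composes two diagonals, so it passes the output of $\mathsf W_{j-1}$ on to $\mathsf W_j$. For $j=0$ it supplies the input $1$. Hence
$$
\int_Z\varepsilon=\int_{\Gr}G_{\rm out}G_{\delta_k}\cdots G_{\delta_1}G_{\rm in}(1).
$$
By Lemma \ref{lemma-programs}, the coefficient of $s_{11}$ is $2^{j-1}$ before $G_{\delta_j}$ is applied, and $G_{\delta_j}$ adds $(4+\delta_j)2^{j-1}$ to the coefficient of $s_2$. So the integral has the stated value. In particular it is not zero, and the plan is balanced.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem 2]
Choose $\delta_1,\dots,\delta_k$ as the binary digits of $\kappa-4(2^k-1)$, and apply Section \ref{subsec-weight} with $a=5$ to the plan above. No bead ends up more than two cells away from its initial place. Hence $0<b_c-c\le10R_0+72$. So $N$, $d$ and $N+10R$ are all smaller than $C'k$ for an absolute constant $C'$. The data $b_c$ and $\bi$ do not depend on $F$ or $q$. The claim now follows from Theorem \ref{thm-criterion} and Proposition \ref{prop-chain}.
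\end{proof}

\begin{proof}[Proof of Theorem 1]
Let $k=\lceil\log_2p\rceil$. The interval in Theorem 2 contains $2^k\ge p$ consecutive positive integers, so it contains a multiple $\kappa$ of $p$. For $C$ large enough we have $e\ge C'k$. Take the data $b_c$ and $\bi$ just constructed, and let $\mu$ and $\lambda$ be the associated partitions from Section \ref{sec-sym}. By Lemma \ref{lemma-weight}, after enlarging $C$, the block of $\lambda$ has weight at most $C\log p$, and $n\le Ce(\log p)^3$.

By Theorem 2, the space $V_\bi$ is zero for $(F,q)$ and non-zero for $(\DC,\zeta)$. By Proposition \ref{prop-res}, the module $D^\lambda$ is non-zero in both cases, and $D^\lambda[\mu]_\bi$ is zero for $(F,q)$ and non-zero for $(\DC,\zeta)$.

The number $\dim X[\mu]_\bi$ is additive in short exact sequences. For a Specht module $X$ it counts tableaux, by (b), so it is the same in both cases. By (c), the decomposition matrix of a block expresses its simple modules through its Specht modules in the Grothendieck group. If the two decomposition matrices of the block of $\lambda$ were equal, then $\dim D^\lambda[\mu]_\bi$ would be the same in both cases. So they are different.

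For the last statement take $q=1$, so that $e=p$. For large $p$ we have $C\log p<p$ and $Cp(\log p)^3<p^2$.
\end{proof}

\end{document}
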